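\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\title{Class Field Theory for $p$-adic Analytic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bA{{\mathbb A}}
\def\bB{{\mathbb B}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
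\def\cZ{{\mathcal Z}}
\def\sH{{\mathscr H}}
\def\an{{\mathrm{an}}}
\def\ab{{\mathrm{ab}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
We establish class field theory, wild ramification included, for smooth partially proper rigid analytic spaces of any dimension over a $p$-adic field. We define a class group by means of classical points and analytic curves. We prove that its characters of finite order are the abelian \'etale covers, up to two terms controlled by the topology of the Berkovich space. For smooth projective varieties this gives the $p$-primary part of higher dimensional local class field theory, which was known in dimension at most two.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
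This paper describes the abelian \'etale covers of a smooth partially proper space over a $p$-adic field in terms of the points and curves on that space.

\subsection{Motivation}
Fix a finite extension $K$ of $\bQ_p$. Tate duality identifies the dual of $H^1(K,\bZ/n)$ with $H^1(K,\mu_n)$. It becomes local class field theory once the second group is recognized as $K^\times/n$.

Li \cite{Li} extended Tate duality, with coefficients $\bQ_p(j)$, to all smooth partially proper spaces $X$ over $K$. This proved a conjecture of Colmez, Gilles and Nizio{\l} \cite{CGN}. His aim was to make the classical applications of arithmetic duality available for spaces such as local Shimura varieties. The most basic of these applications is class field theory.

In degree one, Li's theorem says that $H^1(X,\bQ_p)$ is dual to $H^{2d+1}_c(X,\bQ_p(d+1))$ when $X$ is Stein of dimension $d$. Class field theory asks for two more things. The first is finite coefficients. The open unit disc has infinitely many cyclic covers of degree $p$, although its $H^1$ with coefficients in $\bQ_p$ is that of a point. The second is a presentation of the dual group by generators and relations. This does not follow from duality even for projective varieties, where its $p$-primary part in dimension $>2$ is listed as open in \cite{Lu}. We provide both.

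\subsection{Statement of the main theorem}
Let $X$ be a smooth partially proper rigid analytic space over $K$. Write $|X|$ for its Berkovich topological space and $X_0$ for its set of classical points, and put
$$I(X)=\bigoplus_{x\in X_0}K(x)^\times .$$
This group is covariant in $X$ through norm maps. By local class field theory,
\begin{equation}\label{eq:lcft}
\Hom(I(X),\bZ/n)=\prod_{x\in X_0}H^1(K(x),\bZ/n).
\end{equation}

A \emph{test curve} in $X$ is a morphism $\varphi:Z\to X$, where $Z$ is a connected smooth rigid curve which is affinoid or projective. Let $\partial Z$ be its Shilov boundary, which is empty in the projective case. Two nonzero meromorphic functions $f,g$ on $Z$ have a tame symbol $\partial\{f,g\}\in I(Z)$. Its component at $z$ is
$$\partial_z\{f,g\}=(-1)^{ab}(f^b/g^a)(z),\qquad a=\ord_zf,\quad b=\ord_zg .$$
For $m\geq1$ let $\cR_m(X)\subset I(X)$ be generated by the elements $\varphi_*\partial\{f,g\}$, for all test curves and all $f,g$ such that $|f-1|\leq|p|^m$ on $\partial Z$. The \emph{class group of level $m$} is
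$$\Cl_m(X)=I(X)/\cR_m(X).$$
Finally, let $\sH^1(\bZ/n)$ be the sheaf on $|X|$ associated with $U\mapsto H^1(U,\bZ/n)$.

\begin{theorem}[Class field theory]\label{thm:main}
Let $X$ be a smooth partially proper space over $K$. Let $n\geq1$ and $m\geq v_p(n)+2$.
\begin{enumerate}[leftmargin=*]
\item For $\chi\in\prod_{x\in X_0}H^1(K(x),\bZ/n)$ the following are equivalent:
\begin{enumerate}
\item locally on $|X|$, $\chi$ is the family of fibres of an \'etale $\bZ/n$-torsor;
\item the same holds after pull-back to every smooth partially proper curve;
\item the character of $I(X)$ defined by $\chi$ factors through $\Cl_m(X)$.
\end{enumerate}
Evaluation at classical points is an isomorphism
$$H^0(|X|,\sH^1(\bZ/n))\stackrel{\sim}\longrightarrow\Hom(\Cl_m(X),\bZ/n).$$
\item There is an exact sequence, functorial in $X$,
\begin{equation}\label{eq:main}
\begin{aligned}
0\to H^1(|X|,\bZ/n)\to H^1(X,\bZ/n)&\to\Hom(\Cl_m(X),\bZ/n)\\
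&\to H^2(|X|,\bZ/n)\to H^2(X,\bZ/n).
\end{aligned}
\end{equation}
\end{enumerate}
\end{theorem}

Nothing is assumed about $p$, the dimension, the algebraicity of $X$ or its reduction.

\begin{example}
Suppose that $|X|$ is contractible. This holds for open polydiscs and, by \cite{Ber99}, for connected proper spaces with good reduction. The theorem then takes the classical form. Connected finite abelian \'etale covers $Y\to X$ correspond bijectively to the subgroups $H\subset I(X)$ of finite index that contain some $\cR_m(X)$, and the local reciprocity maps induce $I(X)/H\simeq\Gal(Y/X)$.

For instance, let $X$ be the open unit disc and let $\mu_n\subset K$. A collection of classes $u_x\in K(x)^\times/n$ is the collection of values of a unit of $\cO_K[[T]][1/p]$ if and only if the Hilbert symbols satisfy $\prod_x(u_x,\alpha_x)=1$ for all $\alpha\in\cR_m(X)$.
\end{example}

\begin{example}
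Let $V$ be a connected smooth projective variety over $K$. Let $SK_1(V)$ be the quotient of $I(V)$ by the tame symbols coming from algebraic curves. We deduce, for all $n$ and in every dimension, an exact sequence (Corollary \ref{cor:projective})
\begin{equation}\label{eq:SK1}
H_2(|V^\an|,\bZ/n)\to SK_1(V)/n\to\pi_1^\ab(V)/n\to H_1(|V^\an|,\bZ/n)\to0 .
\end{equation}
In particular $SK_1(V)/p^r\simeq\pi_1^\ab(V)/p^r$ when $V$ has good reduction.
\end{example}

\begin{remark}
\begin{enumerate}[leftmargin=*]
\item Both topological terms occur. The group $H^1(|X|,\bZ/n)$ is nonzero for a Tate curve, and the first map in \eqref{eq:SK1} is nonzero for the surfaces of \cite{Sato} and suitable $n$.
\item Partial properness is needed. On the closed unit disc, take a nonzero constant class on one residue disc and zero on the others. This family satisfies (c) but not (a). There is an overconvergent version for affinoids, and a version for the residue field of any Berkovich point (Corollary \ref{cor:compact}).
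\end{enumerate}
\end{remark}

\subsection{Outline of the proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) amount to a reciprocity law. The main point is the existence theorem (c)$\Rightarrow$(a). We do not use the duality of \cite{Li}. The only duality we need is the one for algebraic curves.

\subsubsection{Curves}
For characters of prime order, the existence theorem on a curve reduces to a Hasse principle for Brauer classes at the boundary. We deduce it from Lichtenbaum's theorem on an auxiliary projective curve.

\subsubsection{Trivialization}
In higher dimension we follow the plan of Wiesend \cite{Wi}, as completed by Kerz and Schmidt \cite{KeSc}: first kill $\chi$ \'etale locally, then descend. Wiesend fibres the variety in curves and uses that the tame covers of the fibres form a finite local system. Analytic fibres have continuous families of covers of degree $p$. We must therefore prove that the covers given fibre by fibre vary analytically.

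We do this with the hypersurface $T^{p^h}=t$, where $T$ is a coordinate on the fibre and $t$ is a coordinate on the base. For large $h$ it contains discs of radius almost one which are so close to vertical that $\chi$ cannot tell them from vertical discs. The induction hypothesis applies to the hypersurface, and one such disc determines the part of a cover that we need.

\subsubsection{Descent}
Here we must compare classical points near an arbitrary Berkovich point, and the space need not have a regular model. We take a Galois alteration, multiply it by the free locus of the regular representation, and divide by the group. This gives a regular scheme on which the given cover is unramified. The comparison can then be made with curves over the finite residue field. The same construction proves a Chebotarev theorem for Berkovich spaces (Theorem \ref{thm:cheb}), which is the injectivity in Theorem \ref{thm:main}(1).

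\begin{remark}[Related work]
\begin{enumerate}[leftmargin=*]
\item Class field theory for projective curves over $K$ is due to Bloch \cite{Bl} and S.~Saito \cite{Sa85}. Hiranouchi \cite{Hi} treated open curves. Sequences like \eqref{eq:SK1}, formulated with the special fibre of a model, were found by Jannsen and Saito \cite{JS}, who settled the case of surfaces. The part prime to $p$ is known in all dimensions \cite{KeSa,Fo}; see \cite{GKR} for tame covers of open varieties. The proofs in \cite{JS,KeSa,Fo} go through Kato's conjectures on Hasse principles, which we do not use.
\item For the Stein curves that come from two-dimensional local rings, the closest results are the idelic class field theories of \cite{Sa87,Su}. We know of no earlier class field theory for general analytic spaces of dimension at least two.
\item Some of our devices are borrowed. The quotient in Section \ref{sec:unram} is the algebraic Borel construction of \cite{To}, and we lift points to it using Neukirch's Frobenius lifts \cite{Ne}. Moving a point by a small polydisc goes back to Berkovich \cite{Ber99}. Lemma \ref{lem:normal} is a variant of a standard normal form for Kummer covers (cf.~\cite{LM}).
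\end{enumerate}
\end{remark}

\subsection*{Organization of the paper}
Section 2 collects the background and two lemmas on translations. Section 3 proves the Chebotarev theorem and descent along a cyclic cover. Section 4 treats curves. Section 5 contains the trivialization step, the proof of the main theorem and its corollaries.

\subsection*{Notations and conventions}
We write $\cO_K$ and $k$ for the ring of integers and the residue field of $K$. We use Berkovich spaces. A \emph{smooth space} is a separated smooth $K$-analytic space of pure dimension in the sense of \cite{Ber93}. It has no boundary, and these are the spaces attached to smooth partially proper rigid varieties. A \emph{smooth curve} is a smooth space of dimension one. A space over a finite extension of $K$ is also regarded as a space over $K$. We write $H^i(X,-)$ for \'etale cohomology, $\cH(\xi)$ for the completed residue field at $\xi$, and $c(\xi)$ for the restriction of a class $c$ to $\cH(\xi)$. The open polydisc of radius $\varepsilon$ is $\bB^d(\varepsilon)$, and $\|\cdot\|_r$ is the Gauss norm of radius $r$.

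The letter $\ell$ denotes any prime, \emph{possibly equal to $p$}. When $\mu_\ell\subset K$ we identify $\mu_\ell$ with $\bZ/\ell$. The Kummer class of a unit $u$ is $(u)$. We put
$$m(n)=v_p(n)+2,\qquad\theta=|p|^{p/(p-1)}.$$
On a reduced affinoid, or in a complete field, $1+f$ is an $n$-th power if $\|f\|\leq|p|^{m(n)}$. It is a $p$-th power if $\|f\|<\theta$, and an $\ell$-th power for $\ell\neq p$ if $\|f\|<1$.

\section{Preliminaries}

\subsection{Families of characters}
We use the following standard facts; see \cite[\S\S1.2, 3.4, 3.5, 4.2]{Ber93} and \cite{Du}.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item Finite \'etale covers of the germ $(X,\xi)$ correspond to finite \'etale $\cH(\xi)$-algebras. Moreover $\varinjlim_{U\ni\xi}H^i(U,\bZ/n)=H^i(\cH(\xi),\bZ/n)$.
\item A smooth space is locally isomorphic to an open subset of $V^\an$, where $V$ is an integral affine $K$-scheme with an \'etale map $t:V\to\bA^d$. (Apply (F1) and Krasner's lemma to an \'etale chart.) Classical points are dense.
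\item A smooth morphism has a section over some \'etale neighbourhood of each point of its image.
\item A smooth curve $Z$ over any complete field has $H^2(|Z|,\bZ/n)=0$. Discs are contractible. Closed discs and closed annuli have trivial Picard group.
\end{enumerate}
The Leray spectral sequence from the \'etale site to $|X|$ gives an exact sequence, with coefficients $\bZ/n$,
\begin{equation}\label{eq:leray}
0\to H^1(|X|)\to H^1(X)\to H^0(|X|,\sH^1)\to H^2(|X|)\to H^2(X).
\end{equation}
We regard $H^1(-,\bZ/n)$ as the $n$-torsion of $H^1(-,\bQ/\bZ)$.

\begin{definition}
A \emph{family} on $X$ is an element $\chi=(\chi_x)$ of finite order in $\prod_{x\in X_0}H^1(K(x),\bQ/\bZ)$. It is \emph{geometric} if it is the family of values of a class in $H^1(X,\bZ/n)$ for some $n$. It is \emph{locally geometric} if it is geometric near every point of $|X|$. It is \emph{reciprocal} if the character attached to it by \eqref{eq:lcft} kills $\cR_m(X)$ for some $m$.
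\end{definition}

Families pull back along morphisms, by restriction of Galois cohomology classes. This is dual to push-forward on $I(-)$. All three properties are preserved by pull-backs and differences.

\begin{lemma}\label{lem:transfer}
Let $\chi$ be a family on $X$ killed by $n$. Let $(X',\xi')\to(X,\xi)$ be \'etale, with $e=[\cH(\xi'):\cH(\xi)]$ prime to $n$. If the pull-back of $\chi$ is geometric near $\xi'$, then $\chi$ is geometric near $\xi$.
\end{lemma}

\begin{proof}
By (F1) we may assume that $X'\to X$ is finite of degree $e$ and that the pull-back comes from a class $c'$ on $X'$. The corestriction of $c'$ has the values $e\chi_x$.
\end{proof}

\subsection{Translations}\label{sec:transl}
Let $X\subset V^\an$ and $t$ be as in (F2), and let $\xi\in X$. An \'etale morphism is a local isomorphism at any point where the residue field does not change. Hence there are a neighbourhood $X_1$ of $\xi$, a number $\varepsilon>0$ and a morphism
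\begin{equation}\label{eq:tau}
\tau:X_1\times\bB^d(\varepsilon)\to X,\qquad \tau(x,0)=x,\quad t(\tau(x,b))=t(x)+b .
\end{equation}
The first lemma will show that our families are invariant under small translations. The second moves $\xi$ to a point lying over the generic point of $V$.

\begin{lemma}\label{lem:rigid}
Let $Y$ be a smooth space and $\chi$ a family on $Y\times\bB^d(\varepsilon)$. For $L/K$ finite, $y\in Y(L)$ and $b\in L^d\setminus0$, consider the map $s\mapsto(y,sb)$ on the disc $|s|<\varepsilon/|b|$ over $L$. Suppose that the pull-back of $\chi$ to each such disc comes from a class with coefficients in $\bZ/n$. Then, on $Y\times\bB^d(|p|^{m(n)}\varepsilon)$, the family $\chi$ is the pull-back of its restriction to $Y\times\{0\}$.
\end{lemma}

\begin{proof}
It suffices to show that a class $c\in H^1(-,\bZ/n)$ on the closed disc of radius $|p|^{-m(n)}$ over $L$, with $c(0)=0$, vanishes on the closed unit disc. Over $L(\mu_n)$ we have $c=(f)$ for a unit $f$ with $f(0)=1$. Then $\|f-1\|_1\leq|p|^{m(n)}$, so $c$ vanishes on the unit disc over $L(\mu_n)$. On the unit disc over $L$ it therefore comes from $H^1(L,\bZ/n)$, and it is zero because $c(0)=0$.
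\end{proof}

\begin{lemma}\label{lem:move}
In the situation of \eqref{eq:tau}, let $\delta\in|K^\times|$ with $\delta<\varepsilon$. There is a point $\xi_\delta\in X$ over the generic point of $V$ with the following property. For every neighbourhood $W$ of $\xi_\delta$ and every prime $\ell$, there are an unramified extension $L/K$ of degree prime to $\ell$, a vector $b\in L^d$ with $|b|\leq\delta$, and a point $\xi_L\in X_{1,L}$ over $\xi$, such that $\tau(\xi_L,b)\in W$.
\end{lemma}

\begin{proof}
Let $\xi_\delta$ be the image under $\tau$ of the Gauss point of the closed polydisc of radius $\delta$ over $\cH(\xi)$. No nonzero polynomial vanishes at $t(\xi_\delta)$, so $\xi_\delta$ lies over the generic point. A neighbourhood of the Gauss point in this polydisc contains the preimage of a nonempty Zariski open subset of its reduction. That subset has a point whose coordinates lie in an extension of $k$ of degree prime to $\ell$, since the union of these extensions is an infinite field. Lift this point to $b$.
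\end{proof}

\subsection{Alterations and fibrations}
We need three results from geometry.

\begin{theorem}[{\cite[Theorem 5.13]{dJ}}]\label{thm:dJ}
Let $\cV$ be an integral projective flat $\cO_K$-scheme and $F$ a finite Galois extension of its function field $K(\cV)$. There are a regular integral projective flat $\cO_K$-scheme $\cY$, a finite group $\Gamma$ acting on it, and a $\Gamma$-invariant alteration $\cY\to\cV$ such that:
\begin{enumerate}
\item $K(\cY)/K(\cV)$ is Galois with group $\Gamma$ and contains $F$;
\item the reduced special fibre of $\cY$ has strict normal crossings, and for each component $E$ of it and each $\gamma\in\Gamma$, either $\gamma E=E$ or $\gamma E\cap E=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.7.2]{Ber93}}]\label{thm:elem}
Let $X\to S$ be a smooth morphism of relative dimension one between smooth spaces, and let $\xi\in X$. After an \'etale base change on $S$, a point over $\xi$ has an open neighbourhood of the form
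$$\overline X\setminus\coprod\nolimits_j(S\times E_j).$$
Here $\overline X\to S$ is a smooth proper curve with geometrically connected fibres, and the $E_j$ form a finite nonempty set of closed discs. The embedding of $\coprod_jS\times E_j$ as an analytic domain of $\overline X$ extends to closed discs of strictly larger radii.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{Po}, \cite{CP}}]\label{thm:bertini}
Let $D$ be a connected regular quasi-projective variety of positive dimension over a finite field. Every finite set of closed points of $D$ lies in the regular locus of an integral curve in $D$.
\end{theorem}

To obtain the last statement from the references, cut repeatedly by hypersurfaces. The smooth sections through the given points have positive density, and the irreducible sections have density one.

\section{Classical Points}
In this section we compare the classical points near a given Berkovich point.

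\subsection{Removing the ramification}\label{sec:unram}
Call an $\cO_K$-scheme $\cB$ an \emph{snc model} if it is regular, integral, flat and quasi-projective of dimension at least two, and its reduced special fibre has strict normal crossings. A \emph{neighbourhood of its tube} is an open subset of $\cB_K^\an$ containing all points that have a specialization in $\cB_k$. A point $x$, of a scheme or of an analytic space, is \emph{inert} for a class $\psi\in H^1(-,\bZ/\ell)$ if $\psi(x)\neq0$.

\begin{proposition}\label{prop:borel}
Assume $\mu_\ell\subset K$. Let $X\subset V^\an$ be as in {\rm(F2)}, let $u\in\cO(V)^\times$, and put $\psi=(u)$. Let $\xi\in X$ be an inert point over the generic point of $V$. Then there are an snc model $\cB$, a component $D$ of its special fibre, a neighbourhood $B$ of its tube and a morphism $\phi:B\to X$ such that:
\begin{enumerate}
\item $\phi^*\psi$ comes from a class in $H^1(\cB,\bZ/\ell)$ which is nonzero on $D$;
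\item every inert classical point of $X$ close enough to $\xi$ is the image of an inert classical point of $B$ that specializes into $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a strictly affinoid neighbourhood $U\subset X$ of $\xi$ and an integral projective flat $\cO_K$-scheme $\cV$ with $V$ open in $\cV_K$. By Raynaud's theory of formal models, after an admissible blow-up there is an open $\cU\subset\cV$ such that $U$ is the set of points specializing into $\cU_k$. Apply Theorem \ref{thm:dJ} with $F=K(V)(u^{1/\ell})$.

Let $\tilde\xi\in\cY_K^\an$ lie over $\xi$, and let $G\subset\Gamma$ be its stabilizer. The alteration is a $\Gamma$-torsor over a dense open subset of $V$, hence over a neighbourhood of $\xi$. So $G=\Gal(\cH(\tilde\xi)/\cH(\xi))$, and $G$ acts on $u^{1/\ell}$ through a nontrivial character $\nu$. Let $E$ be a component of $\cY_k$ containing the specialization of $\tilde\xi$. This specialization is fixed by $G$, so $G$ preserves $E$ by Theorem \ref{thm:dJ}(2). Let $\cY'$ be the preimage of $\cU$ and put $E'=E\cap\cY'$, which is nonempty.

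Let $A\subset\bA^G_{\cO_K}$ be the open subscheme of tuples with pairwise distinct coordinates. The group $G$ acts freely on $A$ by permuting coordinates. Put
$$\cB=(\cY'\times A)/G,\qquad D=(E'\times A)/G .$$
The quotient map is an \'etale $G$-torsor, so $\cB$ is regular and its reduced special fibre has normal crossings. The components of that fibre are regular by Theorem \ref{thm:dJ}(2). Let $B$ be the preimage of $X$ under $\cB_K^\an\to\cV_K^\an$. It is a neighbourhood of the tube because $\cB$ maps to $\cU$. The torsor and the character $\nu$ define a class on $\cB$ which extends $\phi^*\psi$. It is nonzero on $D$ since $E'\times A$ is irreducible. This proves (1).

The points specializing into $E$ form an open set. Hence $\xi$ has a neighbourhood $\Omega\subset U$ over which there is a $G$-torsor $\tilde\Omega\subset\cY_K^\an$, all of whose points specialize into $E'$. Let $x\in\Omega_0$ be inert, and let $L/K(x)$ be the splitting field of the torsor $\tilde\Omega_x$. Choose $\sigma\in\Gal(L^{\mathrm{ur}}/K(x))$ which moves $u(x)^{1/\ell}$ and acts on $K(x)^{\mathrm{ur}}$ as a positive power of Frobenius. This is possible because elements with the second property are dense. The fixed field $M$ of $\sigma$ is finite over $K(x)$, and $M^{\mathrm{ur}}=L^{\mathrm{ur}}$ (see \cite[IV, \S4]{Ne}).

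Over $M$ the torsor $\tilde\Omega_x$ is therefore unramified, and $\psi(x)$ is still nonzero. The torsor extends to an \'etale $G$-torsor $\cP$ over $\cO_M$. By properness of $\cY$ we get an equivariant map $\cP\to\cY'$ sending the closed points into $E'$. This induces $(\cP\times A)/G\to\cB$. The source is smooth over $\cO_M$ with geometrically irreducible special fibre. By Lang--Weil and Hensel's lemma it has a point over the integers of an unramified extension of $M$ of degree prime to $\ell$. The class $\psi(x)$ stays nonzero over this extension. The resulting classical point of $B$ proves (2).
\end{proof}

Call a classical point in the tube of an snc model \emph{transversal} if its closure meets the reduced special fibre in a reduced point. Every closed point $z$ in the regular locus of the reduced special fibre is the specialization of a transversal point $x$: complete a local equation of the reduced special fibre to a regular system of parameters, and set the other parameters equal to zero. The local field $K(x)$ has residue field $k(z)$. So for a class defined on the model, $x$ is inert exactly when $z$ is.

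\subsection{A Chebotarev theorem}

\begin{theorem}\label{thm:cheb}
Let $X$ be a smooth space and $c\in H^1(X,\bZ/n)$. If $c(x)=0$ for all $x\in X_0$, then $c(\xi)=0$ for all $\xi\in|X|$.
\end{theorem}

\begin{proof}
Suppose $c(\xi)\neq0$. After replacing $c$ by a multiple and shrinking $X$, we may assume that $c$ has prime order $\ell$. We may adjoin $\mu_\ell$, since this is an extension of degree prime to $\ell$. Regular functions on Zariski neighbourhoods are dense in $\cH(\xi)$. So we may also assume that $X\subset V^\an$ and $c=(u)$ with $u\in\cO(V)^\times$.

Shrink $X_1$ and $\varepsilon$ in \eqref{eq:tau} until $u(\tau(x,b))/u(x)$ is so close to $1$ that it is an $\ell$-th power. If $c$ vanished near $\xi_\delta$, then by Lemma \ref{lem:move} it would vanish at $\xi_L$. It would then vanish at $\xi$, because $[\cH(\xi_L):\cH(\xi)]$ is prime to $\ell$. Hence $c(\xi_\delta)\neq0$, and Proposition \ref{prop:borel} applies at $\xi_\delta$.

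By the Chebotarev theorem over finite fields, every dense open subset of $D$ has an inert closed point. Choose one in the regular locus of the reduced special fibre and lift it to a transversal point of $B$. Its image $x\in X_0$ has $c(x)\neq0$, a contradiction.
\end{proof}

Combining this with \eqref{eq:leray} and (F4) gives the following.

\begin{corollary}\label{cor:cheb}
Evaluation identifies $H^0(|X|,\sH^1(\bZ/n))$ with the group of locally geometric families killed by $n$. On a smooth curve, each such family comes from a class with coefficients in $\bZ/n$. On an open disc this class is unique. \qed
\end{corollary}

We call a family \emph{geometric on curves} if its pull-back to every smooth curve is geometric.

\subsection{Descent along a cyclic cover}
Let $\psi\in H^1(X,\bZ/\ell)$. A family $\chi$ vanishes on the cover defined by $\psi$ exactly when $\chi_x\in\bF_\ell\cdot\psi(x)$ for all $x$. In that case we write
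$$\chi_x=\lambda(x)\psi(x),\qquad\lambda(x)\in\bF_\ell,$$
at the inert classical points. We show that $\lambda$ is constant near each Berkovich point, starting with the unramified case.

\begin{lemma}\label{lem:unram}
Let $\cB$ be an snc model, $B$ a neighbourhood of its tube and $\psi\in H^1(\cB,\bZ/\ell)$. Let $\chi$ be a family on $B$ which is geometric on curves and vanishes on the cover defined by $\psi$. Then, for each component $D$ of $\cB_k$, the function $\lambda$ is constant on the inert classical points specializing into $D$.
\end{lemma}

\begin{proof}
Put $e=\dim D$.

\emph{Step 1: relative curves.} Let $\cZ\subset\cB$ be a regular locally closed subscheme of dimension two, flat over $\cO_K$. On the smooth curve $Z=\cZ_K^\an\cap B$ the family $\chi$ comes from a class $c$. Apply Theorem \ref{thm:cheb} on the cover of $Z$ defined by $\psi$. It gives $c(\zeta)\in\bF_\ell\cdot\psi(\zeta)$ for all $\zeta\in|Z|$. By (F1), $\lambda$ therefore extends to a locally constant function on the set of inert points of $|Z|$.

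Let $z\in\cZ_k$ be an inert closed point. Let $a,b$ be regular parameters at $z$ such that the special fibre lies in $\{ab=0\}$. Each of the divisors $\{a=0\}$ and $\{b=0\}$ defines a point of $Z$, divisorial if the divisor is vertical and classical if it is horizontal. We claim:
\begin{equation}\label{eq:edge}
\text{these two points are inert and have the same value of $\lambda$.}
\end{equation}
Indeed, the cover of $\cZ$ defined by $\psi$ has a single point $\tilde z$ over $z$, and $a,b$ are regular parameters there. The monomial semivaluations in $a,b$ at $\tilde z$ that extend the valuation of $K$ form a path between the points defined by the two divisors (cf.~\cite[\S2.4]{MN}). The deck group fixes $\tilde z$, $a$ and $b$, so it fixes this path pointwise. The image of the path in $Z$ thus consists of inert points, and \eqref{eq:edge} follows.

\emph{Step 2: one component.} Let $x,x'$ be inert transversal points specializing to $z,z'\in D$. We show that $\lambda(x)=\lambda(x')$. Every dense open subset of $D$ has inert closed points. By comparing with a third point, we may assume $z\neq z'$.

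By Theorem \ref{thm:bertini} there is an integral curve $\Delta\subset D$ through $z$ and $z'$ which is regular at both. On a small affine neighbourhood $\Spec R\subset\cB$ of $\{z,z'\}$, the ideal of $\Delta$ in $D$ has $e-1$ generators. By transversality, the ideal $J\subset R$ of the closure of $\{x,x'\}$ maps onto the ideal of $\{z,z'\}$ in $D$. Lift the generators to $J$ and let $\cZ$ be their zero scheme. After shrinking, $\cZ$ is regular and flat of dimension two, with reduced special fibre $\Delta$. It contains the closures of $x$ and $x'$ as divisors transversal to $\Delta$. By \eqref{eq:edge}, both $\lambda(x)$ and $\lambda(x')$ equal the value of $\lambda$ at the point defined by $\Delta$.

For each $D$ with $\psi|_D\neq0$, write $\lambda(D)$ for this common value.

\emph{Step 3: two components.} Let $z$ be an inert closed point lying on exactly two components $D,D'$. We show that $\lambda(D)=\lambda(D')$. Complete local equations $a,b$ of $D,D'$ to a regular system of parameters at $z$. Let $\cZ$ be cut out near $z$ by the other $e-1$ parameters. After shrinking, $\cZ$ meets $D$ and $D'$ in regular integral curves $\Delta$ and $\Delta'$ through $z$. The class $\psi$ is nonzero on both, so each has inert closed points away from the other components. Hence $\cZ$ contains inert transversal points specializing into $\Delta$ and into $\Delta'$. Three applications of \eqref{eq:edge} show that they have the same value of $\lambda$.

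\emph{Step 4: arbitrary points.} Let $x$ be any inert classical point, with specialization $z\in D$. Then $z$ is inert. The blow-up of $\cB$ at $z$ satisfies the hypotheses of the lemma with the same $B$. On it, $x$ specializes into the exceptional divisor $D_1$. The strict transform of $D$ meets $D_1$ in a projective space over $k(z)$. This space has a closed point of degree prime to $\ell$ over $k(z)$ lying on no third component. That point is inert, so $\lambda(D_1)=\lambda(D)$ by Step 3. After finitely many such blow-ups the closure of $x$ becomes regular and transversal. Hence $\lambda(x)=\lambda(D)$.
\end{proof}

\begin{proposition}\label{prop:cyclic}
Assume $\mu_\ell\subset K$. Let $X$ be a smooth space and $\psi\in H^1(X,\bZ/\ell)$. A family on $X$ which is geometric on curves and vanishes on the cover defined by $\psi$ is locally geometric.
\end{proposition}

\begin{proof}
Let $\chi$ be the family and $\xi\in|X|$. We may assume $X\subset V^\an$ and $\psi=(u)$ with $u\in\cO(V)^\times$. By Lemma \ref{lem:rigid}, after decreasing $\varepsilon$ the family $\tau^*\chi$ is the pull-back of $\chi|_{X_1}$. By Lemmas \ref{lem:move} and \ref{lem:transfer}, it is then enough to show that $\chi$ is geometric near $\xi_\delta$. So we may assume that $\xi$ lies over the generic point of $V$.

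If $\psi(\xi)=0$, then $\chi=0$ near $\xi$. Otherwise apply Proposition \ref{prop:borel}, and then Lemma \ref{lem:unram} to $\phi^*\chi$. An inert point of $B$ and its image have the same value of $\lambda$. Hence $\chi=\lambda(D)\psi$ near $\xi$.
\end{proof}

\section{Curves}

\subsection{The reciprocity law}
Berkovich's trace map for smooth curves \cite[Theorem 6.2.1]{Ber93} is defined for every $n$ invertible in the ground field. Together with the invariant map of $K$, it gives for each smooth curve $Y$ a map
$$H^4_c(Y,\mu_n^{\otimes2})\to\bZ/n .$$
For $x\in Y_0$, this map sends the Gysin image of a class in $H^2(K(x),\mu_n)$ to the invariant of that class.

\begin{proposition}\label{prop:recip}
A family on $X$ which is killed by $n$ and geometric on curves kills $\cR_{m(n)}(X)$. In particular, locally geometric families are reciprocal.
\end{proposition}

\begin{proof}
Let $Z\to X$ be a test curve, and let $f,g$ be given with $|f-1|\leq|p|^{m(n)}$ on $\partial Z$. The interior $Z^\circ=Z\setminus\partial Z$ is a smooth curve, so the family comes from some $c\in H^1(Z^\circ,\bZ/n)$. Let $\Pi$ be the finite set of zeros and poles of $f$ and $g$. The function $f$ is an $n$-th power on an open neighbourhood of $\partial Z$ disjoint from $\Pi$. The complement $\Phi$ of this neighbourhood is a compact subset of $Z^\circ$.

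The class $c\cup(f)\cup(g)\in H^3(Z^\circ\setminus\Pi,\mu_n^{\otimes2})$ vanishes on $Z^\circ\setminus\Phi$. So its boundary in $H^4_\Pi(Z^\circ,\mu_n^{\otimes2})$ maps to zero in $H^4_\Phi$, and hence in $H^4_c$. Up to a sign independent of $x$, the component of this boundary at $x\in\Pi$ is the Gysin image of $c(x)\cup(\partial_x\{f,g\})$. Taking the trace gives $\sum_xc(x)(\partial_x\{f,g\})=0$.
\end{proof}

\subsection{The existence theorem in prime order}
Let $C$ be a connected smooth projective curve over $K$, and let $\mu_\ell\subset K$. We use the following results.
\begin{itemize}[leftmargin=*]
\item For $C'\subset C$ open, the groups $H^i(C',\bZ/\ell)$ are finite, and $H^3_c(C',\bZ/\ell)$ is dual to $H^1(C',\bZ/\ell)$. This is Poincar\'e duality combined with Tate duality.
\item A Brauer class on $C$ which vanishes at all closed points is zero \cite{Lic}.
\item For a strictly affinoid domain $Z\subset C^\an$, the rational functions without poles on $Z$ are dense in $\cO(Z)$ \cite{FM}.
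\item For any field $M\supset K$, the symbol map $K_2(M)/\ell\to H^2(M,\bZ/\ell)=\mathrm{Br}(M)[\ell]$ is bijective \cite{MS}.
\end{itemize}

\begin{proposition}\label{prop:curve}
Assume $\mu_\ell\subset K$. A reciprocal family killed by $\ell$ on a smooth curve is geometric.
\end{proposition}

\begin{proof}
Let $\chi$ be such a family on $X$, killing $\cR_m(X)$ with $m\geq3$. By Corollary \ref{cor:cheb} the statement is local. So we may assume that $X$ is open in $C^\an$, with $C$ as above. Put $M=K(C)$. Around a given point choose connected strictly affinoid neighbourhoods $Z_1\subset Z_2\subset Z\subset X$, each in the interior of the next. We show that $\chi|_{Z_1}$ comes from $H^1(Z_2,\bZ/\ell)$.

\emph{Step 1: the image of $H^1(Z_2,\bZ/\ell)$ in $H^1(Z_1,\bZ/\ell)$ is finite.} The group $\Pic(Z_2)$ is a quotient of $\Pic(C)$ in which the closed points outside $Z_2$ die. These points generate a subgroup of finite index. Indeed, for some finite $L/K$ they contain an open subset of $C(L)$. Differences of points of this subset generate an open subgroup of the $L$-points of the Jacobian, and its norm is open in the compact group of $K$-points. So $\Pic(Z_2)$ is finite.

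By the Kummer sequence it remains to consider $\cO(Z_2)^\times$. The units of absolute value $1$ on $\partial Z_2$ form a subgroup with finitely generated quotient. This subgroup is bounded, and $\cO(Z_2)\to\cO(Z_1)$ is a compact operator. Since $K$ is locally compact, the image of the subgroup lies in a compact subgroup of $\cO(Z_1)^\times$. It is therefore finite modulo the open subgroup of $\ell$-th powers.

Thus $H^1(Z_2,\bZ/\ell)$ defines a finite dimensional space of linear forms on $I(Z_1)/\ell$. It suffices to prove that $\chi(\alpha)=0$ for every $\alpha\in I(Z_1)$ killed by all these forms. Fix such an $\alpha$, with support $\Pi$.

\emph{Step 2: a Brauer class with residues $\alpha$.} Let $\Sigma$ be a finite set of closed points outside $Z_2$, and let $j$ be the inclusion of $C\setminus\Sigma$. By purity $\alpha$ defines an element of $H^3_\Pi(C,j_!\bZ/\ell)$. Its image in $H^3_c(C\setminus\Sigma,\bZ/\ell)$ is orthogonal to $H^1(C\setminus\Sigma,\bZ/\ell)$, so it is zero. The localization sequence then gives a class in $H^2(C\setminus\Pi,\bZ/\ell)$ which has residues $\alpha$ and vanishes on $\Sigma$. This group is finite. Hence a single class $\beta\in H^2(C\setminus\Pi,\bZ/\ell)$ has residues $\alpha$ and vanishes at every closed point outside $Z_2$.

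\emph{Step 3: $\beta(\eta)=0$ for every $\eta\in\partial Z$.} Write $\beta=\sum_i\{a_i,b_i\}$ over $M$. Choose a strictly affinoid domain $Z_3\ni\eta$ which is disjoint from $Z_2$ and on which the $a_i$ are units. By approximation on $Z_2\sqcup Z_3$ there are $e_i\in M^\times$ with
$$|e_i-1|\leq|p|^3\ \text{ on }Z_2,\qquad|e_ia_i-1|\leq|p|^3\ \text{ at }\eta .$$
Choose $\ell$-th roots of the $e_ia_i$ in $\cH(\eta)$. They generate the function field $M'\subset\cH(\eta)$ of a smooth projective curve $\tilde C$ over $C$.

At a closed point of $\tilde C$ over $Z_2$, both $e_i$ and $e_ia_i$ are $\ell$-th powers in the completion of $M'$. So $\beta$ vanishes in that completion. At a closed point not over $Z_2$, the class $\beta$ is unramified with value zero by Step 2. Hence $\beta$ is a Brauer class on $\tilde C$ that vanishes at all closed points. It is therefore zero over $M'$, and so over $\cH(\eta)$.

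\emph{Step 4: conclusion.} Let $U\subset M^\times$ be the group of $f$ with $|f-1|\leq|p|^m$ on $\partial Z$. We claim that
\begin{equation}\label{eq:K2}
K_2(M)/(\ell K_2(M)+\{U,M^\times\})\longrightarrow\bigoplus_{\eta\in\partial Z}K_2(\cH(\eta))/\ell
\end{equation}
is injective. By weak approximation, $M^\times/UM^{\times\ell}=\bigoplus_\eta Q_\eta$ with $Q_\eta=\cH(\eta)^\times/\ell$. The source of \eqref{eq:K2} is the quotient of $\bigoplus_{\eta,\eta'}Q_\eta\otimes Q_{\eta'}$ by the elements $(a_\eta)_\eta\otimes(1-a_\eta)_\eta$, where the $a_\eta\in\cH(\eta)\setminus\{0,1\}$ can be chosen independently.

If $a_\eta$ is a small $\ell$-th power, then $a_\eta$ and $1-a_\eta$ are both trivial in $Q_\eta$. Making this choice at all points but one gives the Steinberg relations in $Q_\eta\otimes Q_\eta$. Now make it at all points but two, say $\eta\neq\eta'$. Take $a_\eta$ small in an arbitrary class of $Q_\eta$, and $1-a_{\eta'}$ small in an arbitrary class of $Q_{\eta'}$. The resulting relations kill $Q_\eta\otimes Q_{\eta'}$. This proves the claim.

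By Step 3 and \eqref{eq:K2}, we have $\beta=\sum\{f_i,g_i\}$ in $K_2(M)/\ell$ with $f_i\in U$. Taking tame symbols on $Z$ gives $\alpha\in\cR_m(X)+\ell I(X)$. Hence $\chi(\alpha)=0$.
\end{proof}

\section{Class Field Theory}
We now pass to higher dimension. We first study covers of degree $p$ of an annulus. We then show that reciprocal families vanish \'etale locally, and deduce the main theorem.

\subsection{Kummer classes on an annulus}
For $a>1$ let $A(a)$ be the annulus $a^{-1}\leq|T|\leq a$. A unit on $A(a)$ has a unique factorization
$$u=\kappa\,T^i\,u^+(T)\,u^-(T^{-1}),$$
where $\kappa$ is a constant and $u^\pm$ are units on the closed disc of radius $a$ with $u^\pm(0)=1$. In this subsection the ground field is $\bC_p$.

\begin{lemma}\label{lem:normal}
Let $1\leq a'<a$, and let $N$ satisfy $(a'/a)^N<\theta$. Let $u$ be a unit on $|T|\leq a$ with $u(0)=1$. There is a polynomial
$$P=1+\sum_{j\leq N,\ p\nmid j}b_jT^j,\qquad\|P-1\|_a\leq1,$$
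such that $u/P$ is a $p$-th power on $|T|\leq a'$.
\end{lemma}

\begin{proof}
Write $u=\sum b_jT^j=u_0+u_1$, where $u_0$ collects the exponents divisible by $p$. Put $e=\|u_0-1\|_a<1$. The unit $w=1+\sum_{j\geq1}b_{pj}^{1/p}T^j$ satisfies $\|w^p-u_0\|_a\leq|p|e^{1/p}$. We have
$$u/w^p=(1+u_1/u_0)\,(u_0/w^p),$$
and $u_1/u_0$ involves only exponents prime to $p$. So replacing $u$ by $u/w^p$ replaces $e$ by a number at most $|p|e^{1/p}$. The iterates of $e\mapsto|p|e^{1/p}$, starting from $1$, converge to $\theta$. We may therefore assume $ea'/a<\theta$.

Let $P$ be the truncation of $1+u_1$ in degree $N$. Then $\|u-P\|_{a'}<\theta$, so $u/P$ is a $p$-th power on $|T|\leq a'$.
\end{proof}

The next lemma says that one almost maximal disc inside the unit circle controls $u^+$.

\begin{lemma}\label{lem:offcentre}
Given $a>1$ and $0<r<1$, there is $\rho<1$ with the following property. If a unit $u$ on $A(a)$ is a $p$-th power on a disc $|T-z|\leq\rho$ with $|z|=1$, then $u^+$ is a $p$-th power on $|T|\leq r$.
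\end{lemma}

\begin{proof}
Choose $N$ with $a^{-N}<\theta$, and then $\rho<1$ with $\rho^{(2N+1)p/(p-1)}>r$. Apply Lemma \ref{lem:normal} with $a'=1$ to $u^+$ and $u^-$, obtaining polynomials $P$ and $Q$. For some $0\leq i<p$, the function
$$q=T^iP(T)Q(T^{-1})$$
is then a $p$-th power on the disc $\Delta=\{|T-z|\leq\rho\}$. Put $\delta=\max(|i|,\|P-1\|_1,\|Q-1\|_1)$, where $|i|$ is the $p$-adic absolute value. Since $\|P-1\|_r\leq r\delta$, it suffices to prove $r\delta<\theta$. We may assume $\delta>\theta$.

Consider $\omega=Tq'/q$ on the unit circle. Its Laurent expansion has constant term $i$. Its positive part $TP'/P$ has norm $\|P-1\|_1$, because the exponents in $P-1$ are prime to $p$. Likewise its negative part has norm $\|Q-1\|_1$. So $\|\omega\|_1=\delta$. The function $T^NP(T)Q(T^{-1})$ has absolute value $1$ on the unit circle, and its product with $\omega$ is a polynomial of degree at most $2N$. Expanding this polynomial at $z$ gives
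$$\sup\nolimits_\Delta|\omega|\geq\delta\rho^{2N}.$$

On the other hand, $q/q(z)=w^p$ on $\Delta$ with $w(z)=1$, and $\sup_\Delta|w^p-1|\leq\delta$. Since $\delta>\theta$, the binomial formula gives $\sup_\Delta|w-1|\leq\delta^{1/p}$. As $\omega=pTw'/w$, we obtain
$$\sup\nolimits_\Delta|\omega|\leq|p|\,\delta^{1/p}\rho^{-1}.$$
The two estimates give $\delta\leq\theta\rho^{-(2N+1)p/(p-1)}<\theta/r$.
\end{proof}

\subsection{Variation in a fibration}\label{sec:variation}
In this subsection and the next, we fix $d\geq2$ and make the induction hypothesis
\begin{equation}\label{eq:IH}
\text{reciprocal families in dimension $d-1$ are locally geometric.}
\end{equation}
Assume $\mu_\ell\subset K$. Let $\chi$ be a reciprocal family killed by $\ell$ on a smooth space $X$ of dimension $d$, and let $\xi\in|X|$. By Proposition \ref{prop:curve}, $\chi$ is geometric on curves. Our aim is to kill $\chi$ on an \'etale neighbourhood of $\xi$, so we may replace $X$ by such a neighbourhood at any time.

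By Theorem \ref{thm:elem} we may assume $X=\overline X\setminus\coprod_j(S\times E_j)$, with $S$ smooth of dimension $d-1$. Let $s\in|S|$ be the image of $\xi$. Enlarge $K$, and invert and rescale the coordinates on the discs. We obtain coordinates $T_j$ and a radius $a>1$ in $p^{\bQ}$ such that:
\begin{itemize}[leftmargin=*]
\item the discs $S\times\{|T_j|\geq a^{-1}\}$, centred at $T_j=\infty$, are embedded disjointly in $\overline X$ and do not contain $\xi$;
\item $E_j\subset\{|T_j|>a\}$.
\end{itemize}
Fix radii $a^{-1}<r<1<a'<a$.

For $x\in S_0$, the restriction of $\chi$ to the fibre $X_x$ comes from a class $c_x$. On the $j$-th annulus $A(a)\subset X_x$, this class is the Kummer class of a unit $u_{j,x}$. The factor $u_{j,x}^+$ is what prevents $c_x$ from extending meromorphically across the missing disc. When we replace $S$ by an \'etale neighbourhood of $s$, we pull back all these data.

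\begin{proposition}\label{prop:variation}
After replacing $S$ by an \'etale neighbourhood of $s$, there are polynomials $P_j\in\cO(S)[T_j]$ such that:
\begin{enumerate}
\item $P_j(0)=1$, and the zero locus of $P_j$ is finite \'etale over $S$ and lies in $\{|T_j|>a'\}$;
\item for every $x\in S_0$, the unit $u_{j,x}^+/P_{j,x}$ is an $\ell$-th power on $|T_j|\leq r$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\ell\neq p$, take $P_j=1$. Let $\ell=p$. We treat one $j$ at a time and drop it from the notation. Let $\rho$ be given by Lemma \ref{lem:offcentre} for $a'$ and $r$, and choose $\rho<\rho_1<\rho_2<1$.

\emph{Step 1: an almost vertical hypersurface.} After shrinking $S$, choose \'etale coordinates $t_1,\dots,t_{d-1}$ with $|t_1-1|<1$. Let $\tau:S_1\times\bB^1(\varepsilon)\to S$ be the translation \eqref{eq:tau} in the direction $t_1$, where $S_1$ is a neighbourhood of $s$. Apply Lemma \ref{lem:rigid}, with $Y$ the product of $S_1$ and the open annulus $a^{-1}<|T|<a$. After decreasing $\varepsilon$, the two maps
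\begin{equation}\label{eq:close}
(x,T,b)\mapsto(\tau(x,b),T),\qquad(x,T,b)\mapsto(x,T)
\end{equation}
give the same pull-back of $\chi$.

Choose $h$ so large that $|(1+w)^{p^h}-1|<\varepsilon$ for $|w|\leq\rho_2$. Put
$$S'=\{(x,z):z^{p^h}=t_1(x)\}.$$
This space is finite \'etale over $S$. Since $|z|=1$ on it, it maps to $X$ by $T=z$. Let $S'_1$ be the preimage of $S_1$, and define $\iota,\iota':S'_1\times\bB^1(\rho_2)\to X$ by
$$\iota(x,z,w)=\bigl(x,\,z(1+w)\bigr),$$
$$\iota'(x,z,w)=\Bigl(\tau\bigl(x,\,t_1(x)((1+w)^{p^h}-1)\bigr),\,z(1+w)\Bigr).$$
By \eqref{eq:close} we have $\iota^*\chi=\iota'^*\chi$. On the image of $\iota'$ we have
$$t_1=t_1(x)(1+w)^{p^h}=(z(1+w))^{p^h},$$
so $\iota'$ factors through $S'$, which has dimension $d-1$. By \eqref{eq:IH}, the family $\iota^*\chi$ is locally geometric. By Corollary \ref{cor:cheb} it is a section of $\sH^1(\bZ/p)$.

Fix $s'\in S'_1$ over $s$. By (F4), the restriction of this section to the disc $|w|\leq\rho_1$ over $\cH(s')$ is the Kummer class of a unit. By approximation we may take this unit to be a polynomial $g(w)$ whose coefficients are functions near $s'$. The sections $(g)$ and $\iota^*\chi$ agree at every point of this compact disc. So they agree on $S''\times\{|w|\leq\rho_1\}$ for some open neighbourhood $S''$ of $s'$.

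Divide $g$ by $g(0)$. By the uniqueness in Corollary \ref{cor:cheb}, for every classical point $y=(x,z)$ of $S''$,
\begin{equation}\label{eq:g}
g_y(w)/u_x(z(1+w))\ \text{ is a $p$-th power on $|w|<\rho_1$ over $\bC_p$.}
\end{equation}

\emph{Step 2: a compactness argument.} Choose $N,N'$ with $(a'/a)^N<\theta$ and $(\rho/\rho_1)^{N'}<\theta$. Consider tuples $(y,i,P,Q,v)$. Here $y=(x,z)\in S''$ and $0\leq i<p$, and $P,Q,v$ are polynomials with constant term $1$ and degrees at most $N,N,N'$. These tuples form a disjoint union $W$ of $p$ affine spaces over $S''$. Put $q(T)=T^iP(T)Q(T^{-1})$ and
$$\Psi(w)=(1+w)^N\bigl(g(w)q(z)-v(w)^p\,q(z(1+w))\bigr).$$
This is a polynomial in $w$ whose coefficients are analytic functions on $W$. Define a closed subset $F$ and an open subset $O\supset F$ of $W$ by
\begin{align*}
F:&\quad\|P-1\|_{a},\ \|Q-1\|_{a},\ \|v-1\|_{\rho_1}\leq1,&&\|\Psi\|_\rho\leq(\rho/\rho_1)^{N'},\\
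O:&\quad\|P-1\|_{a'},\ \|Q-1\|_{a'},\ \|v-1\|_{\rho}<1,&&\|\Psi\|_\rho<\theta .
\end{align*}

Every classical point $y$ of $S''$ is in the image of $F$. Indeed, Lemma \ref{lem:normal} provides $i,P,Q$ over $\bC_p$ such that $u_x/q$ is a $p$-th power on $A(a')$. By \eqref{eq:g},
$$g_y(w)q(z)/q(z(1+w))=\tilde v(w)^p$$
for a unit $\tilde v$ on $|w|<\rho_1$ with $\tilde v(0)=1$. The coefficients of $\tilde v$ satisfy $|\tilde v_j|\rho_1^j\leq1$. Its truncation $v$ in degree $N'$ gives a point of $F$ over $y$.

The set $F$ is closed in a finite union of relative closed polydiscs, so its image in $S''$ is closed. Classical points are dense, so this image contains $s'$. Hence the fibre $O_{s'}$ is a nonempty open set. It meets the open subset $O'\subset O$ on which $P$ has degree exactly $N$ and nonzero discriminant. By (F3), the map $O'\to S''$ has a section over an \'etale neighbourhood of $s'$. We take this neighbourhood as our new $S$. The section provides $i,P,Q,v$ over it, and $P$ satisfies (1).

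Now consider a classical point of the new $S$, lying over $(x,z)\in S''$. The inequalities defining $O$ show that $g(w)/q(z(1+w))$ is a $p$-th power on $|w|\leq\rho$ over $\bC_p$. By \eqref{eq:g}, the unit $u_x/q$ on $A(a')$ is a $p$-th power on $|T-z|\leq\rho$. By Lemma \ref{lem:offcentre}, $u_x^+/P$ is a $p$-th power on $|T|\leq r$ over $\bC_p$. Its $p$-th root with constant term $1$ has coefficients in the residue field of the classical point. This proves (2).
\end{proof}

\subsection{Trivialization}
The fibres can now be made algebraic, and Wiesend's argument applies.

\begin{proposition}\label{prop:trivial}
In the situation of Section \ref{sec:variation}, the family $\chi$ vanishes on an \'etale neighbourhood of $\xi$.
\end{proposition}

\begin{proof}
Take the $P_j$ of Proposition \ref{prop:variation}. Let $\Sigma\subset\overline X$ be the union of their zero loci and of the sections $T_j=\infty$. It is finite \'etale over $S$. The open set
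$$X'=\overline X\setminus\coprod\nolimits_j\{|T_j|\geq r\}\subset X$$
contains $\xi$ and does not meet $\Sigma$.

Let $x\in S_0$. The function $u_{j,x}P_{j,x}/u_{j,x}^+$ extends meromorphically to the disc $|T_j|>a^{-1}$, with zeros and poles in $\Sigma_x$. On the annulus $a^{-1}<|T_j|<r$, its Kummer class is $c_x$. Gluing the corresponding covers gives a finite cover of $\overline X_x$, \'etale outside $\Sigma_x$, which is algebraic by GAGA. So $c_x|_{X'_x}$ extends to a class $\bar c_x$ on the algebraic curve $\overline X_x\setminus\Sigma_x$.

The divisor $\Sigma$ is ample on the fibres. So over an affinoid neighbourhood of $s$, with algebra $R$, the pair $(\overline X,\Sigma)$ comes from a smooth projective curve over $R$ with a relative \'etale divisor \cite{Co}. The groups $H^1(-,\bZ/\ell)$ of the geometric fibres of $\overline X\setminus\Sigma$ form a finite local system on $\Spec R$ \cite[XIII, \S2]{SGA1}. After an \'etale base change there are thus classes $e_1,\dots,e_g$ on $\overline X\setminus\Sigma$ which give a basis on every geometric fibre. Let $Y\to\overline X\setminus\Sigma$ be the corresponding $(\bZ/\ell)^g$-torsor.

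Each fibre $Y_x$ is geometrically connected, and the pull-back of $\bar c_x$ to it is geometrically trivial. So this pull-back comes from a class $\chi'_x\in H^1(K(x),\bZ/\ell)$. Let $Y'\subset Y^\an$ be the preimage of $X'$. On $Y'$, the family $\chi$ is the pull-back of the family $\chi'$ on $S$.

The morphism $Y'\to S$ is smooth and its image contains $s$. By (F3) it has a section over an \'etale neighbourhood of $s$. There $\chi'$ is a pull-back of $\chi$, so it is reciprocal. By \eqref{eq:IH}, $\chi'$ vanishes on some \'etale neighbourhood $S_2$ of $s$. Then $\chi$ vanishes on $Y'\times_SS_2$, which is an \'etale neighbourhood of $\xi$.
\end{proof}

\subsection{The existence theorem}
We first extend Proposition \ref{prop:cyclic} to arbitrary covers.

\begin{lemma}\label{lem:descent}
A reciprocal family which vanishes on an \'etale neighbourhood of $\xi$ is geometric near $\xi$.
\end{lemma}

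\begin{proof}
We may assume that the family $\chi$ has $\ell$-power order. By (F1), it vanishes on the germ attached to a finite Galois extension $F/\cH(\xi)$, which we take to contain $\mu_\ell$. By Lemma \ref{lem:transfer} we may pass to the fixed field of a Sylow $\ell$-subgroup. So we may assume that $\Gal(F/\cH(\xi))$ is an $\ell$-group and that $\mu_\ell\subset K$. We argue by induction on the order of this group.

If the group is nontrivial, let $(X',\xi')\to(X,\xi)$ correspond to a cyclic subextension of degree $\ell$. By induction, $\chi$ comes from a class $c'$ near $\xi'$. By Theorem \ref{thm:cheb}, $c'(\xi')$ is invariant under $\Gal(X'/X)$. Since $H^2(\bZ/\ell,\bQ/\bZ)=0$, it is the restriction of a class in $H^1(\cH(\xi),\bQ/\bZ)$. Spread this out to a class $c$ near $\xi$.

After shrinking $X$, the family $\chi-c$ vanishes on $X'$, so it is killed by $\ell$. It is reciprocal by Proposition \ref{prop:recip}, and hence geometric on curves by Proposition \ref{prop:curve}. By Proposition \ref{prop:cyclic} it is locally geometric.
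\end{proof}

\begin{theorem}\label{thm:exist}
Every reciprocal family on a smooth space is locally geometric.
\end{theorem}

\begin{proof}
We use induction on the dimension $d$, the case $d=0$ being trivial. By Lemma \ref{lem:descent}, it suffices to show that a reciprocal family $\chi$ vanishes \'etale locally.

Suppose first that $\chi$ is killed by a prime $\ell$. We may adjoin $\mu_\ell$. The claim is then Proposition \ref{prop:curve} for $d=1$ and Proposition \ref{prop:trivial} for $d\geq2$. In general, let $\ell$ divide the order of $\chi$. By induction on that order, $\ell\chi$ vanishes on an \'etale neighbourhood of a given point. On this neighbourhood the previous case applies to $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (a)$\Rightarrow$(b) is clear. Corollary \ref{cor:cheb} and Proposition \ref{prop:recip} give (b)$\Rightarrow$(c), since $\cR_m(X)\subset\cR_{m(n)}(X)$. Theorem \ref{thm:exist} and Corollary \ref{cor:cheb} give (c)$\Rightarrow$(a) and the isomorphism in (1). Substituting this isomorphism into \eqref{eq:leray} gives (2).
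\end{proof}

On an algebraic variety it is enough to test on algebraic curves.

\begin{corollary}\label{cor:algebraic}
Let $V$ be a smooth variety over $K$ and $\chi$ a family on $V^\an$. Suppose that for every smooth algebraic curve $C\to V$, the pull-back of $\chi$ comes from $H^1(C,\bZ/n)$. Then $\chi$ is locally geometric.
\end{corollary}

\begin{proof}
We may assume that there is an \'etale map $t:V\to\bA^d$. Consider the translation \eqref{eq:tau} around a given point. Each disc $s\mapsto\tau(x,sb)$ factors through the preimage in $V$ of a line, which is a smooth algebraic curve. By Lemma \ref{lem:rigid}, after decreasing $\varepsilon$ the family $\tau^*\chi$ is the pull-back of $\chi|_{X_1}$.

We check condition (b) of Theorem \ref{thm:main} on $X_1$. Let $\varphi:Z\to X_1$ be a smooth curve. Working locally on $Z$, we may assume that $Z$ is open in $C^\an$ for a smooth affine curve $C$, and that some $t'\in\cO(C)^d$ satisfies $|t'-t\circ\varphi|<\varepsilon$ on $Z$. The map $\varphi'=\tau(\varphi,t'-t\circ\varphi)$ has $\varphi'^*\chi=\varphi^*\chi$. Since $t\circ\varphi'=t'$, it factors through the smooth algebraic curve $C\times_{\bA^d}V$. So $\varphi^*\chi$ is geometric.
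\end{proof}

\begin{corollary}\label{cor:projective}
Let $V$ be a connected smooth projective variety over $K$ and $n\geq1$. Then the sequence \eqref{eq:SK1} is exact and $SK_1(V)/n$ is finite. If $V$ has good reduction, the reciprocity map $SK_1(V)/n\to\pi_1^\ab(V)/n$ is an isomorphism.
\end{corollary}

\begin{proof}
For a smooth projective curve $C$, the map $SK_1(C)/n\to\pi_1^\ab(C)/n$ is injective \cite{Sa85}. So every character $SK_1(C)\to\bZ/n$ comes from $H^1(C,\bZ/n)$. A character $SK_1(V)\to\bZ/n$ therefore satisfies the hypothesis of Corollary \ref{cor:algebraic}, and is locally geometric. Conversely, a locally geometric family factors through $SK_1(V)$ by Proposition \ref{prop:recip}. Hence
$$\Hom(SK_1(V),\bZ/n)=\Hom(\Cl_m(V^\an),\bZ/n)\qquad(m\geq m(n)).$$
The space $|V^\an|$ has the homotopy type of a finite complex \cite{HL}. By GAGA, $H^1(V^\an,\bZ/n)$ is the finite group $H^1(V,\bZ/n)$. So \eqref{eq:SK1} is obtained by dualizing \eqref{eq:main}. In the case of good reduction, $|V^\an|$ is contractible \cite{Ber99}.
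\end{proof}

We end with the versions for affinoids and for points.

\begin{corollary}\label{cor:compact}
Let $X$ be a smooth space and $m\geq v_p(n)+2$.
\begin{enumerate}
\item Let $W\subset X$ be an affinoid domain. The sequence \eqref{eq:main} is exact for $W$ if its middle term is replaced by $\varinjlim_U\Hom(\Cl_m(U),\bZ/n)$, where $U$ runs through the open neighbourhoods of $W$.
\item For every $\xi\in|X|$ we have
$$H^1(\cH(\xi),\bZ/n)\simeq\varinjlim_{U\ni\xi}\Hom(\Cl_m(U),\bZ/n).$$
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), pass to the limit in \eqref{eq:main}. The topological and the \'etale cohomology of $W$ are the direct limits of those of its neighbourhoods \cite[\S4.3]{Ber93}. For (2), take stalks in Theorem \ref{thm:main}(1) and use (F1).
\end{proof}

\end{document}
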